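# Dispersal and collapse of a self-gravitating scalar field: the optimal norm and its threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two main results for the spherically symmetric Einstein–scalar field equations, with datum $h_0=\partial_r(r\phi)$ on an outgoing cone. Both concern the scale-invariant seminorm
$$N(h_0)^2=\sup_{X>0}\iint_{0<y<z<X}\frac{(h_0(y)-h_0(z))^2}{(X-y)^2}\,dy\,dz .$$
The first is that the solution is globally regular if $N\le c$ and geodesically incomplete if $N>C$, where $c$ and $C$ are absolute constants. Hence $N$ is, up to equivalence, the weakest seminorm in which a small data theorem can hold. The second is that, for data of small mean oscillation, the transition takes place asymptotically at $N=1$. It follows that Christodoulou's theorem for data of small total variation extends to data of small $p$-variation if and only if $p\le2$. For every $p>2$, smooth compactly supported data of arbitrarily small $p$-variation form trapped spheres.

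## 1 Introduction

A spherical wave governed by
$$\mathrm{Ric}=2\,d\phi\otimes d\phi,\qquad \Box\phi=0 \tag{1.1}$$
may pass through the centre and disperse, or it may collapse. A basic problem is to decide from the initial datum which of these happens. The datum is one function $h_0=\partial_r(r\phi)$ of the area radius on an outgoing light cone. Since $h_0(r)\mapsto h_0(ar)$ is a symmetry, one looks for a scale-invariant criterion. For the vacuum equations without symmetry, the existence of a scale-invariant smallness condition was conjectured by Klainerman [8].

For (1.1), Christodoulou [2] proved dispersal for data that are small in a weighted $C^1$ norm. In [4] he replaced this by the scale-invariant condition
$$\int_0^\infty|h_0'|\,dr\le\varepsilon. \tag{1.2}$$
Luk and Oh [9] obtained sharp decay rates, and Luk, Oh and Yang [10] treated slowly decaying data of infinite total variation. Recently Shen and Wan [12] proved stability for small data in weighted seminorms, at borderline decay and with half a derivative, and showed that these thresholds are sharp. In the other direction, Christodoulou [3] proved that a trapped sphere forms if an annulus of small relative width $\delta$ carries mass $\Delta m$ with
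$$2\Delta m/r\gtrsim\delta\log(1/\delta). \tag{1.3}$$
Conditions (1.2) and (1.3) measure different things, and many data satisfy neither. The transition between the two regimes has been studied mainly numerically, starting with Choptuik [1]; see the survey [7].

We show that the single quantity $N$ governs both regimes. Small $N$ implies global regularity, and global regularity implies $N\le C$ (Theorem 6.1). By homogeneity, every seminorm whose smallness guarantees global regularity must dominate $N$. So, as regards global regularity and up to the value of the constant, our condition contains every small data theorem stated in terms of a seminorm of $h_0$.

For data of small BMO norm we find the threshold itself (Theorem 6.2). Let $S(X)$ be the double integral in the definition of $N$. Let $\lambda(X,X)$ be the factor by which the radial spacing of ingoing rays issuing near radius $X$ has contracted when they reach the centre. Below the threshold,
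$$\lambda(X,X)^2=1-S(X)+o(1)\qquad\text{as }\|h_0\|_{BMO}\to0. \tag{1.4}$$
Informally, an oscillation of the datum of size $a$ arrives with size $a/\lambda$. It lowers $\log\lambda$ by a multiple of $a^2/\lambda^2$, and so it lowers $\lambda^2$ by a multiple of $a^2$. The contributions of different scales therefore add. The proofs make this precise by estimating the interaction of two scales with a factor that decays geometrically in their separation.

To compare with the earlier conditions, note that $N$ is at most the $2$-variation of $h_0$, and at most its $\dot H^{1/2}$ seminorm. In view of [12], we claim no novelty for the half-derivative consequence. Smooth monotone approximations of a step of height $a$ have $N\le a$ and unbounded $\dot H^{1/2}$ seminorm. On the other side, $n$ alternating steps of height about $n^{-1/2}$ can produce a trapped sphere, although (1.3) fails on every annulus of the initial cone.

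We work with $C^1$ data throughout, and the constants in our criteria do not depend on the $C^1$ norm. We do not construct solutions for rough data, and we prove nothing outside spherical symmetry.

## 2 A square function and $p$-variation

A *datum* is a function $h_0\in C^1[0,\infty)$. We call it *asymptotically flat* if $h_0'(x)=O(x^{-5/2})$ as $x\to\infty$.

**Definition 2.1.** For $X>0$ put
$$S(X)=\iint_{0<y<z<X}\frac{(h_0(y)-h_0(z))^2}{(X-y)^2}\,dy\,dz,\qquad N(h_0)=\sup_XS(X)^{1/2}.$$
When $X$ is fixed, $\operatorname{osc}(\ell)$ denotes the standard deviation of $h_0$ on $[X-\ell,X]$ for normalized Lebesgue measure. Its supremum over $0<\ell\le X<\infty$ is the BMO norm $\|h_0\|_*$. The $p$-variation, as in Young [13], is
$$V_p(h_0)=\sup_{x_0<\dots<x_n}\Big(\sum_i|h_0(x_i)-h_0(x_{i-1})|^p\Big)^{1/p}.$$

Note that $\ell\operatorname{osc}(\ell)^2=\min_c\int_{X-\ell}^X(h_0-c)^2$ is nondecreasing in $\ell$.

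**Lemma 2.1.** *We have*
$$S(X)=\operatorname{osc}(X)^2+2\int_0^X\operatorname{osc}(\ell)^2\,\frac{d\ell}{\ell}, \tag{2.1}$$
$$\|h_0\|_*\le N(h_0)\le V_2(h_0),\qquad N(h_0)^2\le\iint_{0<y<z}\frac{(h_0(y)-h_0(z))^2}{(z-y)^2}\,dy\,dz .$$

**Proof:** Start from
$$\operatorname{osc}(\ell)^2=\ell^{-2}\iint_{X-\ell<y<z<X}(h_0(y)-h_0(z))^2\,dy\,dz.$$
This gives $\operatorname{osc}(\ell)^2\le S(X)$, and it gives (2.1) by Fubini's theorem. The last inequality follows from $z-y\le X-y$.

For the bound by $V_2$, substitute $y=X-\ell$, $z=X-t\ell$, and cut the range of $\ell$ at the points $t^jX$:
$$S(X)=\int_0^1dt\int_{tX}^X\sum_{j\ge0}\big(h_0(X-t^j\ell)-h_0(X-t^{j+1}\ell)\big)^2\frac{d\ell}\ell .$$
The right side is at most $V_2^2\int_0^1\log(1/t)\,dt=V_2^2$. ◇

**Example 2.1.** For each $\eta\in(0,1)$ and each even $n$ there is $H\in C_c^\infty(0,1)$ with
$$0\le H\le1,\qquad V_p(H)^p\le n\quad(p\ge1),\qquad N(H)^2\ge(1-\eta)n .$$
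Take the step function that starts at $0$ and jumps alternately by $+1$ and $-1$ at the points $1-\theta^j$, $1\le j\le n$. For $t>\theta$, the interval $(1-\ell,1-t\ell)$ contains at most one jump. It contains the $j$-th exactly when $\theta^j<\ell<\theta^j/t$. Thus $S(1)\ge n\int_\theta^1\log(1/t)\,dt$. Now take $\theta$ small, mollify, and use Fatou's lemma.

## 3 Estimates on characteristic strips

Write the metric as $-\Omega^2du\,dv+r^2d\sigma_{S^2}$. The axis is $u=v$, the initial cone is $u=0$, and $r(0,v)=v$. Set
$$\lambda=r_v,\qquad \nu=r_u,\qquad f=1-\mu=1-\frac{2m}r=-\frac{4\lambda\nu}{\Omega^2},\qquad q=\frac\mu f,\qquad b=\frac{q|\nu|}{r},$$
$$\alpha=\frac{r\phi_v}\lambda,\qquad\beta=\frac{r\phi_u}\nu,\qquad h=\frac{(r\phi)_v}\lambda=\phi+\alpha .$$
On outgoing cones we write $\partial_r=\lambda^{-1}\partial_v$. The equations are [4, 10]
$$\lambda_u=\nu_v=-b\lambda,\qquad(\lambda h)_u=-b\lambda\phi,\qquad 2m_v=f\alpha^2\lambda,\qquad2m_u=f\beta^2\nu, \tag{3.1}$$
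with $r=m=0$ on the axis and $h(0,\cdot)=h_0$.

A solution is *regular* on a region if $\lambda,\nu,\phi,(r\phi)_u,(r\phi)_v$ are $C^1$ there and $\lambda,-\nu,f>0$. In that case $m\ge0$. Moreover $m$ and $|\nu|$ are nondecreasing in $v$, while $m$ and $\lambda$ are nonincreasing in $u$. In particular $\lambda\le1$.

**Definition 3.1.** A datum is *globally regular* if its solution is regular on $T_X=\{0\le u\le v\le X\}$ for every $X$.

If a datum is not globally regular, its maximal development is future null geodesically incomplete. Indeed, on an ingoing ray $r$ is a decreasing concave function of the affine parameter, by Raychaudhuri's equation. So a complete ray $v=X$ must reach a regular point of the axis. The past of that point is $T_X$, and $\lambda>0$ there because $(r\lambda)_u=-\Omega^2/4<0$.

We use two standard facts.

* **Local existence** ([2]; see [10, §2.1]). A datum has a unique local regular solution, for a time depending only on its $C^1$ norm. Hence a regular solution on $\{u<u_0,\ v\le X\}$, with $u_0<X$, extends past $u_0$ if $\lambda^{-1}$ and $\partial_rh$ are bounded.
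* **Extension away from the axis** ([3]; see the formulation in [6, §4]). Suppose a characteristic rectangle without its future vertex lies in the development, with $\lambda\ge0$ and $\inf r>0$ on it. Then the vertex lies in the development too.

Differentiating and using (3.1) gives
$$(\lambda\alpha)_u=-\lambda\phi_u,\qquad\partial_u\log\frac\lambda f=\frac{\beta^2\nu}r,\qquad\partial_r\log\frac{|\nu|}f=\frac{\alpha^2}r, \tag{3.2}$$
$$\partial_rb=\frac{|\nu|(\alpha^2-2\mu)}{fr^2},\qquad\partial_u(\lambda^2\partial_rh)=\frac{\lambda^2|\nu|\,\alpha(\alpha^2-3\mu)}{fr^2}, \tag{3.3}$$
$$2m_{uv}=\frac{f\lambda|\nu|}r\big((1+\alpha\beta)^2-1\big)\ge-\frac{\lambda|\nu|}r. \tag{3.4}$$
Put $\psi(\delta)=\delta(2+\log(1/\delta))$. On $(0,1]$ this function is increasing and at most $C\delta^{1/2}$. The next lemma is a form of Christodoulou's criterion [3].

**Lemma 3.1.** *Let the solution be regular on $[u,v_1)\times[v_1,v_2]$, with $r(u',v_1)\to0$ as $u'\to v_1$. Put $r_i=r(u,v_i)$ and $w=r_2-r_1$. Then*
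$$2m(u,v_2)-2m(u,v_1)\le r_2\,\psi(w/r_2).$$

**Proof:** If $r_1\le w$, use $2m(u,v_2)\le r_2\le2w$. Otherwise choose $u_*$ with $r(u_*,v_1)=w$. Since $\lambda$ decreases in $u$, we have $2m(u_*,v_2)\le r(u_*,v_2)\le2w$. Integrating (3.4) bounds the left side by
$$2w+\int_{v_1}^{v_2}\lambda(u,v)\log\frac{r(u,v)}{r(u_*,v)}\,dv\le2w+w\log\frac{r_2}w .\qquad◇$$

We also need an auxiliary lower bound on $f$.

**Lemma 3.2.** *There is an absolute $c_0>0$ such that $f\ge c_0$ on $T_X$ whenever the solution is regular on $T_X$.*

**Proof:** At each point off the axis, form $r^{-1}\int\alpha^2dr$ along the outgoing segment from the axis, and $r^{-1}\int\beta^2|dr|$ along the ingoing segment to the axis. Let $V<\infty$ be the supremum of all these numbers. The reflection $(u,v)\mapsto(X-v,X-u)$ preserves the equations and exchanges the two kinds. So it suffices to estimate the first kind, and Lemma 3.1 also holds along ingoing rays.

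Fix $(u_0,v_0)$, of radius $R$. For this proof, reparametrize $v$ so that $\lambda(u_0,\cdot)=1$. Define $v_1$ and $u_1$ by $r(u_0,v_1)=R/4$ and $r(u_1,v_1)=R/8$. On $[u_0,u_1]\times[v_1,v_0]$ we have $r\ge R/8$, and $r$ drops by at least $R/8$ along each ingoing ray.

Let $\theta_0=2^{-11}$. Suppose $y\in[v_1,v_0]$ and $f(u_0,y)\le\delta_0$. By the reflected Lemma 3.1, $f\le\delta_0+\psi(\theta)$ at the point of the ray $v=y$ with radius $(1-\theta)r(u_0,y)$. At $\theta=\theta_0$, therefore,
$$\log\frac1\lambda\ge\int_0^{\theta_0}\Big(\frac1{\delta_0+\psi(\theta)}-1\Big)d\theta .$$
Since $1/\psi$ is not integrable at $0$, we can fix an absolute $\delta_0>0$ for which this gives $\lambda\le\theta_0$. On such a ray $\int\lambda^2|dr|\le2\theta_0R$, so
$$\Big|\int_{u_0}^{u_1}\lambda\phi_u\,du\Big|^2\le\frac{64}{R^2}\cdot VR\cdot2\theta_0R=128\,\theta_0V .$$
By (3.2),
$$\alpha^2(u_0,y)\le2\theta_0(\lambda\alpha^2)(u_1,y)+256\,\theta_0V.$$
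These rays thus contribute at most $258\,\theta_0VR\le VR/4$ to $\int_0^R\alpha^2dr$. The rays with $f>\delta_0$ contribute at most $2m/\delta_0\le R/\delta_0$. The part $r\le R/4$ contributes at most $VR/4$. Hence $V\le2/\delta_0$.

Finally $\partial_r(rf)=1-f\alpha^2$. By Jensen's inequality,
$$f=\frac1r\int_0^r\exp\Big(-\int_{r'}^r\frac{\alpha^2}{r''}dr''\Big)dr'\ge\exp\Big(-\frac1r\int_0^r\alpha^2dr'\Big)\ge e^{-2/\delta_0}.\qquad◇$$

Now fix a *reference ray* $v=X$. Denote the values of $r,\lambda,\phi$ on it by $R,\Lambda,\Phi$, and the values of other quantities by a bar. Parametrize the ray by $\tau=\log(X/R)$, with $\tau'$ corresponding to $u'$. By (3.1) and (3.2),
$$\frac{d\Lambda}{d\tau}=-\bar q\Lambda,\qquad\frac d{d\tau}\frac\Lambda{\bar f}=-\bar\beta^2\frac\Lambda{\bar f},\qquad\bar\mu(\tau)\le e^{\tau-\tau'}\bar\mu(\tau')\quad(\tau'\le\tau). \tag{3.5}$$
Integrating $\partial_u[\lambda(h-\Phi)]=-b\lambda(\phi-\Phi)-\lambda\Phi_u$ along $v=y$ gives our basic representation
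$$h_0(y)=c(u)+\big(\lambda(h-\Phi)\big)(u,y)+E_1+E_2. \tag{3.6}$$
Here $c(u)=\Phi(0)+\int_0^u\Lambda\Phi_u\,du'$ does not depend on $y$, and
$$E_1=\int_0^ub\lambda(\phi-\Phi)\,du',\qquad E_2=-\int_0^\tau(\lambda-\Lambda)\bar\beta\,d\tau'.$$
Also $(h-\Phi)^2=\alpha^2+\partial_r[r(\phi-\Phi)^2]$. So on each cone
$$\int_{r_1}^R(h-\Phi)^2dr\le\int_{r_1}^R\alpha^2dr,\qquad\min_c\int_0^R(h-c)^2dr=\int_0^R\alpha^2dr\ge\bar\mu R. \tag{3.7}$$
For the second formula, note that $\Phi$ is the mean of $h$ over $0\le r\le R$.

Let $J$ be an interval with $X$ as one endpoint. On each cone, let $R\delta$ and $R\xi$ be the increments of $r$ and $2m$ across $v\in J$. If $X$ is the right endpoint, then $\xi\le\bar\mu$.

**Lemma 3.3.** *Suppose $\gamma R\le r\le2R$ and $f\ge c>0$ on $[0,u]\times J$. Then on this strip, with $C=C(\gamma,c)$,*
$$\Big|\log\frac\lambda\Lambda\Big|\le C\int_0^{\tau}(\xi+\bar\mu\delta)\,d\tau',\qquad|\phi-\Phi|\le C(\xi\delta)^{1/2},\qquad b\,du\le C(\bar\mu+\xi)\,d\tau .$$

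**Proof:** Since $\partial_r\log|\nu|=q/r$, we have $|\nu|\,du\le CR\,d\tau$. Also $\mu\le C(\bar\mu+\xi)$ and $\int_J\alpha^2dr\le CR\xi$. The third bound follows at once. The second follows from $\partial_r\phi=\alpha/r$ and the Cauchy–Schwarz inequality. For the first, use $\log\lambda=-\int_0^ub\,du'$ and integrate the formula for $\partial_rb$ across $J$. ◇

## 4 Dispersal below the threshold

**Theorem 4.1.** *For each $\eta\in(0,1)$ there are $\varepsilon,C>0$ with the following property. If $N(h_0)^2\le1-\eta$ and $\|h_0\|_*\le\varepsilon$, then $h_0$ is globally regular, and for all $u\le X$*
$$\mu(u,X)\le C\|h_0\|_*^2,\qquad\lambda(u,X)^2\ge1-S(X)-C\|h_0\|_*^{1/2}\ge\eta/2. \tag{4.1}$$
*If $h_0$ is also asymptotically flat, then the development is future causally geodesically complete and its Bondi mass tends to zero.*

**Proof:** Put $\sigma=\|h_0\|_*$, which we may assume positive, and $\lambda_*=\sqrt\eta/2$. Constants $C$ depend only on $\eta$, and $\sigma$ is small in terms of $\eta$. Suppose that the solution is regular on $T_{X_0}\cap\{u\le u_0\}$ and satisfies there
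$$\mu\le\sigma,\qquad\lambda\ge\lambda_*. \tag{4.2}$$
By (3.7), this holds strictly at $u=0$. It implies $q\le2\sigma$ and $\lambda_*(v-u)\le r\le v-u$. We proceed in five steps.

**Step 1: Distortion of the rays.** Fix $(u,X)$ in this region, off the axis. Put
$$d=X-u,\qquad J=[u,X],\qquad u_1=\max(0,u-d).$$
Let $\|\cdot\|$ be the norm of $L^2(J,dy/d)$. For $u'\le u$, the quantity $e^{\tau-\tau'}$ is comparable to $(X-u')/d$. For $u_1\le u'\le u$ we have $\tau-\tau'\le C_1:=\log(2/\lambda_*)$.

First suppose $u_1>0$ and let $u'\le u_1$. Then $r\ge\lambda_*R/2$ on $J$, and $\delta(\tau')\le Ce^{-(\tau-\tau')}$. By (3.4),
$$(R\xi)(\tau')\le2m(u,X)+\int_u^X\log\frac{r(u',y)}{r(u,y)}\,dy\le Cd\,(1+\tau-\tau').$$
Hence $\xi(\tau')\le\min(\sigma,Ce^{-(\tau-\tau')/2})$. Lemma 3.3 gives, on $[0,u_1]\times J$,
$$|\log(\lambda/\Lambda)|\le C\sigma^{1/2}e^{-(\tau-\tau')/4},\qquad|\phi-\Phi|\le C\bar\mu(\tau')^{1/2}e^{-(\tau-\tau')/2}. \tag{4.3}$$

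Next let $u_1\le u'\le u$. Put
$$M=2m(u_1,X),\qquad\rho=M/\sigma\le2d,\qquad Z(r)=1+\log_+(\rho/r).$$
By the monotonicity of $m$, on these cones we have, for $v\le X$,
$$\mu\le\sigma\min(1,\rho/r),\qquad\int_0^r\alpha^2dr'\le2\sigma\min(r,\rho),\qquad|\phi-\Phi|\le C\sigma^{1/2}Z(r). \tag{4.4}$$
The third bound follows from the second by applying the Cauchy–Schwarz inequality on each interval $[2^jr,2^{j+1}r]$.

Between $u_1$ and $u$, the function $\log\lambda(\cdot,y)$ decreases by $\int q\,|dr|/r\le2\sigma Z(r(u,y))$. From now on $Z$ means $Z(r(u,y))$. We have $\|Z\|\le C$, and $Z\le C$ at $y=X$. Combining this with (4.3), we get for all $u'\le u$ and $u<y\le X$
$$|\lambda(u',y)-\Lambda(u')|\le C\sigma^{1/2}Z\,e^{-(\tau-\tau')/4}. \tag{4.5}$$
Using also $\lambda(u,y)\le\lambda(u_1,y)$, we get at time $u$, with $A=1+C\sigma^{1/2}$,
$$\lambda\le A\Lambda,\qquad A^{-1}\Lambda d\le R\le A\Lambda d. \tag{4.6}$$

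**Step 2: The mass in terms of the datum.** Write (3.6) as
$$h_0=c(u)+\Lambda(h-\Phi)+E_0+E_1+E_2,\qquad E_0=(\lambda-\Lambda)(h-\Phi).$$
We claim that $\int_0^RZ^2(h-\Phi)^2dr\le CM$. On $r\ge\rho$ this follows from (3.7) and (4.4). On $r\le\rho$, use $(h-\Phi)^2\le2\alpha^2+C\sigma Z^2$ and sum (4.4) over the intervals $[2^{-j-1}\rho,2^{-j}\rho]$. By (4.5) it follows that $\|E_0\|^2\le C\sigma M/d$.

By (4.4), the part of $E_1$ coming from $[u_1,u]$ is at most $C\sigma^{3/2}Z^2\min(1,\rho/r(u,y))$. Its squared norm is therefore at most $C\sigma^2M/d$. By (4.3) and Lemma 3.3, the rest of $E_1$ is at most
$$C\sigma\int_0^\tau e^{-(\tau-\tau')/2}\bar\mu^{1/2}d\tau'.$$
The term $E_2$ is estimated by (4.5). Finally, $M/d\le C\bar\mu((\tau-C_1)_+)$ by the monotonicity of $m$. Altogether $\sum_i\|E_i\|\le C\sigma^{1/2}\Gamma(\tau)$, where
$$\Gamma(\tau)=\bar\mu\big((\tau-C_1)_+\big)^{1/2}+\int_0^\tau e^{-(\tau-\tau')/4}\big(\bar\mu^{1/2}+|\bar\beta|\big)d\tau'.$$
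By (3.7) and (4.6), $\bar\mu^{1/2}\le A\min_c\|h-c\|$. Hence
$$\Lambda\bar\mu^{1/2}\le A\operatorname{osc}(d)+C\sigma^{1/2}\Gamma(\tau). \tag{4.7}$$

**Step 3: Proof of (4.1).** By (3.5), $\int\bar\beta^2d\tau\le2\sigma+\int\bar q\,d\tau$ on any interval. Also $\int_0^\tau\bar q\,d\tau'\le\log(1/\lambda_*)$. It follows that $\Gamma\le C\sigma^{1/2}$ and, by Young's convolution inequality, that $\int_0^\tau\Gamma^2d\tau'\le C$. The first of these bounds and (4.7) give $\bar\mu\le C\sigma^2$.

Now let $u$ vary along the reference ray. The function $\ell=AR/\Lambda$ starts at $AX$ and satisfies
$$-\frac{d}{d\tau}\log\ell=1-\bar q\ge1-2\sigma.$$
By (4.6), $d\le\min(\ell,X)\le A^2d$. So $\operatorname{osc}(d)\le A\operatorname{osc}(\min(\ell,X))$. Using (2.1),
$$\int_0^\tau\operatorname{osc}(X-u')^2d\tau'\le\frac{A^2}{1-2\sigma}\Big(\operatorname{osc}(X)^2\log A+\int_0^X\operatorname{osc}(\ell)^2\frac{d\ell}\ell\Big)\le\frac{S(X)}2+C\sigma^{1/2}.$$
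Take the $L^2(d\tau)$ norm of (4.7), and use $\bar q\le\bar\mu/(1-\sigma)$. We obtain
$$1-\Lambda^2=2\int_0^\tau\Lambda^2\bar q\,d\tau'\le S(X)+C\sigma^{1/2}.$$
This proves (4.1) on the region, and (4.1) strictly improves (4.2).

**Step 4: Propagation of regularity.** Consider a segment $[u',u'']\times\{y\}$. Let $L>0$ bound $|\partial_rh|$ on the cones $u'\le u\le u''$, for $v\le y$. We claim that
$$\big|(\lambda^2\partial_rh)(u'',y)-(\lambda^2\partial_rh)(u',y)\big|\le C\int(|\alpha|+\mu^{1/2})^3\frac{|dr|}{r^2}\le C\sigma L. \tag{4.8}$$
The first inequality follows from (3.3).

For the second, the formula $\alpha=r^{-1}\int_0^rr'\partial_rh\,dr'$ gives $|\alpha|+\mu^{1/2}\le Lr$ and $|\partial_r\alpha|\le3L/2$. Therefore
$$\frac{2|\alpha|^3}{9L}\le\int_0^r\alpha^2dr'\le2\sigma r.$$
The part of the segment with $r\le\sigma^{1/2}/L$ contributes at most $C\int L^3r\,dr\le C\sigma L$.

If another part remains, let $r_2\ge\sigma^{1/2}/L$ be its smallest radius. At that point $|\alpha|^3\le9\sigma Lr_2$. Integrate $(\lambda\alpha)_u=-\lambda\phi_u$ backwards from it, using the bound on $\int\beta^2d\tau$ from Step 3. Since $\sigma^{1/2}\le(\sigma Lr_2)^{1/3}$, this yields
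$$|\alpha|+\mu^{1/2}\le C(\sigma Lr_2)^{1/3}\big(1+\log(r/r_2)\big)\qquad(r\ge r_2).$$
So this part also contributes at most $C\sigma L$, and (4.8) is proved.

Take $u'=0$, and let $L$ be the maximum of $|\partial_rh|$ on the region. Then $\lambda_*^2L\le\max_{[0,X_0]}|h_0'|+C\sigma L$, so $L\le C\max_{[0,X_0]}|h_0'|$. Local existence and continuity in $u_0$ now give regularity and (4.1) for all $u_0<X_0$. Since $X_0$ is arbitrary, the datum is globally regular.

**Step 5: Completeness.** Let $h_0$ be asymptotically flat. Constants $K$ may depend on $h_0$. We have $|\alpha(0,y)|\le K/(1+y)$. Hence $m\le K$, and $\int\beta^2|dr|\le K$ on every ingoing ray. By (3.2), $|\alpha|+\mu^{1/2}\le Kr^{-1/2}$. The first inequality in (4.8) then gives $|\partial_rh|\le Kr^{-5/2}$.

The function $L(u)=\sup_v|\partial_rh(u,v)|$ is bounded, by Step 4. Applying (4.8) on $[u/2,u]$ gives
$$L(u)\le Ku^{-5/2}+C\sigma\sup_{[u/2,u]}L .$$
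If $2^{5/2}C\sigma\le1/2$, this implies $L(u)\le Ku^{-5/2}$. With $T=1+u$, we conclude that
$$|\partial_rh|\le K(T+r)^{-5/2},\qquad|\alpha|\le K\min(rT^{-5/2},\,T^{-1/2}r^{-1}),\qquad m\le KT^{-2}.$$
In particular the Bondi mass tends to zero.

Pass to the Bondi coordinates of [2], with $dt=2\lambda(u,u)\,du$. Then $1+t$ is comparable to $T$, and the metric is $-g\tilde g\,dt^2-2g\,dt\,dr+r^2d\sigma_{S^2}$, where
$$g=\exp\int_0^r\frac{\alpha^2}{r'}dr',\qquad\tilde g=\frac1r\int_0^rg\,dr',\qquad2h_t=\tilde g\,h_r+\tilde g_r\alpha .$$
Thus $1\le\tilde g\le g\le K$ and $|g_r|+|\tilde g_r|\le KT^{-4}$. It follows that $|\alpha_t|\le KT^{-5/2}$. Since $\int|\alpha|\,dr/r\le KT^{-3/2}$, we also get $|g_t|+|\tilde g_t|\le KT^{-4}$.

Take a future causal geodesic with angular momentum $j$, and put $E=g\tilde g\,\dot t+g\dot r$. Then $\dot t\ge0$, and the geodesic equations are
$$g\ddot t=\big(\tfrac12(g\tilde g)_r-g_t\big)\dot t^2-\frac{j^2}{r^3},\qquad\dot E=\tfrac12(g\tilde g)_t\,\dot t^2+g_t\,\dot t\,\dot r .$$
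When a radial geodesic crosses the axis, $E$ is continuous and $\dot t$ jumps down.

Since $\int T^{-4}dt<\infty$, the inequality $\ddot t\le KT^{-4}\dot t^2$ shows that $\dot t$ is bounded. Then $|\dot E|\le KT^{-4}\dot t(\dot t+|E|)$ shows that $E$, and hence $\dot r$, is bounded. So a geodesic of finite affine length stays in a compact set. This is impossible for a future inextendible causal curve in a globally hyperbolic spacetime. ◇

## 5 A necessary condition for regularity

The converse cannot rely on (4.2), because a regular solution may pass through strong fields. We use only strips that stay away from the axis.

**Theorem 5.1.** *Suppose that the solution is regular on $T_X$.*

*(i) $S(X)\le C$, for an absolute constant $C$.*

*(ii) For each $\eta>0$ there is $\varepsilon>0$, depending only on $\eta$, such that $\|h_0\|_*\le\varepsilon$ implies $S(X)\le1-\lambda(X,X)^2+\eta$.*

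**Proof:** By Lemma 3.2, $f\ge c_0$. We use the reference ray $v=X$, with $0\le\tau<\infty$.

**Step 1: Matching times with scales of the datum.** Define $\ell$, $s$ and $k$ by
$$\frac1{\ell(\tau)}=\frac1X+\int_0^\tau\frac\Lambda R\,d\tau',\qquad s=\log\frac X\ell,\qquad k=\frac{ds}{d\tau}=\frac{\ell\Lambda}R .$$
Since $\Lambda$ decreases, $0<k\le1$. Since $\Lambda\ge\lambda(X,X)>0$, the variable $s$ ranges over $[0,\infty)$. We write $s'=s(\tau')$. Note that $k(0)=1$ and
$$1=k+\bar q+\frac{d\log k}{d\tau}. \tag{5.1}$$
Let $d\omega=\Lambda(\bar q+\bar\beta^2)\,d\tau$. By (3.5), $\omega[\tau,\infty)\le C\Lambda(\tau)$. Put
$$P(s)=\int_0^\tau e^{-(s-s')/4}d\omega(\tau'),\qquad\zeta=\min(1,P/\Lambda).$$
Then $P\le C$. By Fubini's theorem and (3.5), for all $s_1,L\ge0$,
$$\int_{s_1+L}^\infty\Big(P+\frac{\Lambda^2\bar q}k\Big)ds\le C\big(\Lambda(s_1)+e^{-L/4}\big),\qquad\int_0^\infty\frac{\Lambda^2\bar q}k\,ds=\frac{1-\lambda(X,X)^2}2. \tag{5.2}$$

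We also need, for $W(\tau')=\Lambda(\tau')e^{-(s-s')/4}$, the bound
$$\int_0^\tau W\,d\tau'\le7. \tag{5.3}$$
To prove it, multiply (5.1) by $W$ and integrate. The first two terms give at most $4$ and $1$. In the third, integrate by parts, using $\log k\le0$ and $W'\le kW/4$. The result is at most $\frac14\int Wk|\log k|\,d\tau'\le\frac14\int W\,d\tau'$, which can be absorbed.

**Step 2: The strip estimate.** Fix $\gamma\in(0,1/4]$. In this step constants depend only on $\gamma$. Fix $\tau$, corresponding to $u$. For $0<a\le1-2\gamma$, let $J=[X-a\ell(\tau),X]$. Call $a$ *admissible* if $J\subset(u,X]$ and $|\log(\lambda/\Lambda)|\le\gamma$ on $[0,u]\times J$. In that case
$$\delta(\tau')\le e^\gamma a\,k(\tau')e^{-(s-s')}\le1-\gamma,$$
so $r\ge\gamma R$ on the strip.

Lemma 3.1 gives $\xi\le C\delta^{1/2}$, and (3.4) gives $d\xi/d\tau'\ge\xi-\delta/\gamma$. Therefore
$$I(\tau'):=\int_0^{\tau'}(\xi+\bar\mu\delta)\le\xi(\tau')+C\int_0^{\tau'}\delta\le Ca^{1/2}e^{-(s-s')/2}.$$
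We also have $\xi+\bar\mu\delta\le2\bar q$. Splitting the integral at $s'=s-L$ gives, for every $L\ge0$,
$$I(\tau)\le Ce^{-L/2}+2e^{L/4}P/\Lambda.$$
Hence $I(\tau)\le C\zeta^{1/2}$; when $\zeta<1$, take $e^{-L}=\zeta$. By Lemma 3.3, on the strip,
$$|\log(\lambda/\Lambda)|\le C\min(a,\zeta)^{1/2},\qquad|\log(\lambda/\Lambda)|\le C\zeta^{1/4}e^{-(s-s')/4}. \tag{5.4}$$

Choose $a_\gamma\in(0,1/2]$ with $Ca_\gamma^{1/2}\le\gamma/2$. Small values of $a$ are admissible. Admissibility is a closed condition, because $r\ge\gamma R$ keeps the strip away from the axis. When $\min(a,\zeta)\le a_\gamma$, the bound (5.4) strictly improves it. By continuity in $a$, every $a\le1-2\gamma$ with $\min(a,\zeta)\le a_\gamma$ is admissible.

For such $a$, Lemma 3.3 gives
$$|E_1|\le C\int_0^\tau\Lambda\bar q\,\delta^{1/2}d\tau'\le CP\le C\zeta^{1/4}P^{1/2}.$$
By (5.4), (5.3) and the Cauchy–Schwarz inequality,
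$$|E_2|\le C\zeta^{1/4}\int_0^\tau W|\bar\beta|\,d\tau'\le C\zeta^{1/4}P^{1/2}.$$
Let $f_J$ be the minimum of $f(u,\cdot)$ on $J$. Then $f_J\ge\max(c_0,1-\bar\mu/\gamma)$. By (3.7),
$$\frac1{a\ell}\int_J\lambda^2(h-\Phi)^2dy\le\frac{e^\gamma\Lambda}{a\ell}\cdot\frac{\bar\mu R}{f_J}\le\frac{e^\gamma}{af_J}\cdot\frac{\Lambda^2\bar q}k .$$
Thus (3.6) yields
$$\operatorname{osc}(aXe^{-s})\le\Big(\frac{e^\gamma}{af_J}\cdot\frac{\Lambda^2\bar q}k\Big)^{1/2}+C\zeta^{1/4}P^{1/2}. \tag{5.5}$$

**Step 3: Proof of (i).** Take $\gamma=1/4$ and $a=a_0:=a_{1/4}$. This value is admissible at every time. By (5.5) and (5.2),
$$\int_{s_1+L}^\infty\operatorname{osc}(a_0Xe^{-s})^2ds\le C\big(\Lambda(s_1)+e^{-L/4}\big). \tag{5.6}$$
With $s_1=L=0$, this controls the scales $\ell\le a_0X$ in (2.1). For the other scales, $\operatorname{osc}(\ell)^2\le\operatorname{osc}(X)^2/a_0$. By (3.7) on the initial cone, $\operatorname{osc}(X)^2\le1/c_0$. This proves (i).

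**Step 4: Proof of (ii).** Take $\gamma$ small, $a=1-2\gamma$, and $0<\theta\le\min(a_\gamma,\gamma/8)$. Let $s_1\le\infty$ be the first value of $s$ at which $\Lambda\le\theta$. Put
$$G=\{s\in[1,s_1):P(s)\le\theta^2\}.$$
On $G$ we have $P/\Lambda\le\theta$, so $a$ is admissible. Also $\tau\ge s\ge1$. Using (3.5) and $k\le1$,
$$\bar\mu(\tau)\le e\int_{\tau-1}^\tau\bar q\,d\tau'\le e^{5/4}P/\Lambda\le4\theta .$$
Now (5.5) and (5.2) give
$$2\int_G\operatorname{osc}(aXe^{-s})^2ds\le\frac{e^\gamma\,(1-\lambda(X,X)^2)}{(1-2\gamma)(1-4\theta/\gamma)}+C_\gamma\theta^{1/4}.$$

If $s_1<\infty$, apply (5.6) with $L=4\log(1/\theta)$. It shows that the scales below $a_0Xe^{-s_1-L}$ contribute at most $C\theta$ to (2.1).

By (5.2), the set $[0,s_1)\setminus G$ has measure at most $1+C/\theta^2$. So the scales not yet counted have total $d\ell/\ell$-measure at most $C(\gamma,\theta)$. Together with the term $\operatorname{osc}(X)^2$, they contribute at most $C(\gamma,\theta)\varepsilon^2$. Choose $\gamma$, then $\theta$, then $\varepsilon$ small. ◇

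## 6 The threshold and data of small $p$-variation

**Theorem 6.1.** *There are absolute constants $0<c<C$ such that:*

*(i) If $N(h_0)\le c$, then $h_0$ is globally regular. If $h_0$ is also asymptotically flat, its development is future causally geodesically complete.*

*(ii) If $N(h_0)>C$, the development is future null geodesically incomplete.*

*(iii) Let $\|\cdot\|$ be any seminorm on a vector space of data, and suppose that $\|h_0\|\le\varepsilon$ implies global regularity. Then $N\le(C/\varepsilon)\|\cdot\|$ on that space.*

**Proof:** Since $\|h_0\|_*\le N(h_0)$, part (i) is Theorem 4.1 with $\eta=1/2$. Part (ii) follows from Theorem 5.1(i) and the discussion after Definition 3.1. For (iii), apply Theorem 5.1(i) to $th_0$, for every $t>0$ with $t\|h_0\|\le\varepsilon$. ◇

**Theorem 6.2.** *For each $\eta\in(0,1)$ there is $\varepsilon>0$ such that the following hold whenever $\|h_0\|_*\le\varepsilon$.*

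*(i) If $N(h_0)^2\le1-\eta$, then the conclusions of Theorem 4.1 hold, and for every $X$*
$$|\lambda(X,X)^2-1+S(X)|\le\eta .$$

*(ii) If $N(h_0)^2>1+\eta$, the development is future null geodesically incomplete.*

**Proof:** Combine Theorem 4.1 with Theorem 5.1(ii). ◇

**Remark 6.1.** The value $1$ agrees with the explicit scale-invariant solutions of [11, 4]. In those solutions $h$ jumps across one ingoing ray, and the transition occurs when the jump has size $1$. A single step of height $a$ has $N=|a|$.

Incompleteness alone does not provide a trapped sphere. To produce one we use a version of Christodoulou's blueshift instability argument [5]. Fix a nonzero $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and total variation at most $2$.

**Lemma 6.1.** *There is $\kappa_0>0$ with the following property. Suppose $h_0$ is smooth, its solution is regular on $T_X$, and $\kappa:=\lambda(X,X)\le\kappa_0$. Then, for all small $\ell$, the development of*
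$$\tilde h_0(y)=h_0(y)+\kappa^{1/2}\chi\big((y-X)/\ell\big)$$
*contains a trapped sphere.*

**Proof:** The solution on $T_X$ is unchanged. Suppose there is no trapped sphere. Then $\lambda>0$ everywhere, because $(r\lambda)_u<0$. By the extension principle, the solution is regular on $[0,X)\times J$, where $J=[X,X+\ell]$.

Let $u$ be the time at which $R=\kappa^{-2}\ell$ on the reference ray $v=X$. Up to this time $\delta\le\ell/R\le\kappa^2$. By Lemma 3.1,
$$\xi\le2\psi(\delta)\le C(\ell/R)^{1/2}\le C\kappa.$$
By Lemma 3.2, $f\ge c_0-\xi\ge c_0/2$ on the strip. Lemma 3.3 then gives
$$|\log(\lambda/\Lambda)|+|\phi-\Phi|\le C(\ell/R)^{1/2}.$$
We have $\int b\lambda\,du'\le1$, $\int\Lambda\bar\beta^2d\tau'\le1/c_0$ and $\int(\ell/R)\,d\tau'\le\kappa^2$. Hence $|E_1|+|E_2|\le C\kappa$, and (3.6) becomes
$$\tilde h_0(y)=c(u)+(\lambda\alpha)(u,y)+O(\kappa),\qquad y\in J .$$

As $\ell\to0$ we have $\Lambda(u)\to\kappa$. The standard deviation of $\tilde h_0$ on $J$ tends to $\kappa^{1/2}$ times that of $\chi$ on $[0,1]$. So, for small $\kappa_0$ and $\ell$, at time $u$ we have $\lambda\le2\kappa$ on $J$ and $\int_J\lambda^2\alpha^2dy\ge c\kappa\ell$. Therefore
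$$R\xi=\int_Jf\alpha^2\lambda\,dy\ge c'\ell,$$
with $c'>0$ independent of $\kappa$. On the other hand $\delta\le2\kappa^3$, so
$$R\xi\le2R\psi(2\kappa^3)\le C\ell\kappa\log(1/\kappa).$$
This is a contradiction if $\kappa_0$ is small. ◇

**Theorem 6.3.** *(i) Let $1\le p\le2$. If $V_p(h_0)\le c$, the conclusions of Theorem 6.1(i) hold. They also hold if $V_p(h_0)^2\le1-\eta$ and $\|h_0\|_*$ is small in terms of $\eta$.*

*(ii) For every $p>2$ and $\varepsilon>0$ there is $h_0\in C_c^\infty(0,\infty)$ with*
$$\sup|h_0|<\varepsilon,\qquad V_p(h_0)<\varepsilon,\qquad V_2(h_0)<1+\varepsilon,$$
*whose development contains a trapped sphere.*

*Thus both the exponent $2$ and the constant $1$ in (i) are sharp.*

**Proof:** Part (i) follows from $N\le V_2\le V_p$ and Theorems 6.1 and 6.2.

For (ii), fix a small $\eta$ and take $H$ from Example 2.1. Choose $a>0$ with $N(aH)^2=1-\eta$. Then $a\le n^{-1/2}$, so Theorem 6.2(i) applies to $aH$ when $n$ is large. Choose $X$ with $S(X)\ge1-2\eta$ for this datum. Then $\lambda(X,X)^2\le3\eta$.

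Lemma 6.1 now gives $h_0\in C_c^\infty(0,\infty)$ whose development contains a trapped sphere. It satisfies
$$\sup|h_0|\le n^{-1/2}+(3\eta)^{1/4},\qquad V_{p'}(h_0)\le n^{1/p'-1/2}+2(3\eta)^{1/4}\quad(p'\ge2).$$
Take $\eta$ small and then $n$ large. ◇

We have not determined the best constants $c$ and $C$ in Theorem 6.1. Theorem 6.2 and Example 2.1 show that they satisfy $c\le1\le C$. In particular, we do not know whether $V_2(h_0)<1$ implies global regularity without any smallness of $\|h_0\|_*$.
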